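\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ts}{\tilde{\sigma}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Cubic wave equation outside convex obstacles]
{Global solutions for $s>\frac12$ of the defocusing cubic wave equation outside convex obstacles and on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\partial_{tt}u-\Delta u=-u^3$ outside a strictly convex obstacle in $\R^3$, or on a compact three-manifold whose boundary is strictly concave or empty, with Dirichlet conditions. We prove that it is globally well-posed in $H^s\times H^{s-1}$ for all $\frac12<s<1$, without any symmetry assumption. This range is optimal up to the endpoint. Outside an obstacle, global existence below the energy space was known for radial data in the exterior of a ball. We mollify the solution in time and bound the flux of its potential energy through all non-timelike hypersurfaces. An interpolation argument shows that this flux controls the interaction with high frequency waves on time intervals whose size does not depend on the frequency. The boundary is handled by extending waves by zero and estimating their traces near the glancing set.
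\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the problem
\begin{equation}\label{Eqn:NLW}
\partial_{tt}u-\Delta u=-u^3\ \text{ on }\R\times\Omega,\qquad u|_{\partial\Omega}=0,
\end{equation}
with real data $u[0]=(u_0,u_1)$, where $u[t]:=(u(t),\partial_tu(t))$. Throughout, $\cM$ is either Euclidean $\R^3$ or a smooth closed Riemannian three-manifold, and $\Omega\subset\cM$ is an open set whose boundary is smooth, compact, and either empty or \emph{strictly concave}. The latter means the following. In geodesic normal coordinates $(r,y)\in(-r_0,r_0)\times\partial\Omega$, with $r>0$ in $\Omega$, the metric is $dr^2+\kappa_r$, and we require that $\partial_r\kappa_r$ be positive definite at $r=0$. Examples are the exterior of finitely many disjoint smooth convex bodies with positive curvature, a flat torus with such bodies removed, and any closed three-manifold.

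Let $D:=\sqrt{-\Delta}$, with Dirichlet conditions. We write $H^a$ for the Sobolev space with norm $\|\jb{D}^af\|_{L^2(\Omega)}$, and $\cH^a:=H^a\times H^{a-1}$. A solution on a compact interval $J\ni0$ is a function $u\in L^4(J\times\Omega)$ such that
\[
u(t)=u_l(t)-\int_0^t\frac{\sin((t-t')D)}{D}u^3(t')\,dt',\qquad
u_l(t):=\cos(tD)u_0+\frac{\sin(tD)}{D}u_1 .
\]
The Strichartz estimates give local well-posedness in $\cH^{1/2}$ (see \cite{LS,SS}), and the equation is ill-posed below this regularity (see \cite{CCT,BT}). In $\cH^1$ the solutions are global because the energy
\[
\int_\Omega \frac12(\partial_tu)^2+\frac12|\nabla u|^2+\frac14u^4\,dx
\]
is conserved. The question is whether they are global in $\cH^s$ for $\frac12<s<1$.

On $\R^3$, Kenig, Ponce and Vega \cite{KPV} proved this for $s>\frac34$ (see also \cite{GP,BC}), and Roy \cite{Roy3} for $s>\frac{13}{18}$. For radial data, Dodson reached $s>\frac12$ in \cite{Dod1} and $s=\frac12$ in \cite{Dod2}. For radial data outside a ball, and in homogeneous spaces, Xu and Yang \cite{XY} treated $s>\frac34$, and Lin \cite{Lin} recently treated $\frac12\le s\le\frac34$. Higher powers are considered by Xu \cite{Xu}, who points out that the tools of this theory are not available for nonradial solutions or for general obstacles. We know of no result below the energy space for general data outside an obstacle, and of none below $s=\frac34$ on a general closed three-manifold. We prove the following.

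\begin{thm}\label{Thm:Main}
Let $\Omega$ be as above and $\frac12<s<1$. For all real $(u_0,u_1)\in\cH^s$, \eqref{Eqn:NLW} has a unique global solution. It satisfies $u[\cdot]\in C(\R;\cH^s)$, and the map from the data to the solution is continuous from $\cH^s$ to $C([-T,T];\cH^s)$ for every $T$. Moreover there is $C=C(s,\Omega)$ such that
\[
\|u[t]\|_{\cH^s}\le\big(2+|t|+\|(u_0,u_1)\|_{\cH^s}\big)^C,\qquad t\in\R .
\]
\end{thm}

\begin{rem}
The cases $\Omega=\R^3$ and $\Omega=\mathbb T^3$ are included. The endpoint $s=\frac12$ is not reached by our argument.
\end{rem}

We now describe the proof and the plan of the paper. As in the $I$-method \cite{CKSTT} and the Fourier truncation method \cite{Bou}, we estimate the energy of the part $v$ of the solution at frequencies $\lesssim N$; it should have size $N^{2(1-s)}$. We truncate in the time frequency, since time frequencies add exactly in products, whatever $\Omega$ is. As in \cite{Roy2}, the low frequency part is controlled by the potential term of the mollified energy. Here that term is measured on every non-timelike hypersurface. The use of the flux through light cones goes back to J\"orgens \cite{Jor}.

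The main linear estimate says that, on a unit time interval, a wave of frequency $M$ sees the potential $v^2$ as a perturbation of size $M^{0+}(\text{flux}/M)^{1/2}$. At $M=N$ this is $N^{\frac12-s+}$, which is small exactly when $s>\frac12$. No partition of time into short intervals is then needed.

Section \ref{Sec:Strategy} reduces Theorem \ref{Thm:Main} to a bootstrap statement. Section \ref{Sec:Bounds} proves the linear estimate, first on $\cM$, and then on $\Omega$ by extending waves by zero. Sections \ref{Sec:Prelim} and \ref{Sec:Global} close the bootstrap; the high frequencies are handled by an induction on the frequency, in the manner of the long-time Strichartz estimates of \cite{Dod1}. The boundary estimates are proved in the Appendix.

\section{Notation}\label{Sec:Notation}

We write $\Box:=\partial_{tt}-\Delta$, and $\tD$ for $\sqrt{-\Delta}$ on $\cM$. The \emph{spectrum} of a function of $x$ refers to $D$ (or $\tD$). The \emph{joint spectrum} of a function of $(t,x)$ is described by $(\tau,\lambda)$, where $\tau$ is the time frequency and $\lambda$ is the spectral variable of $D$. Space-time norms are over $\R\times\Omega$ unless otherwise stated. Interpolating $H^1\subset L^6$ gives $H^{3/4}\subset L^4$ and $L^{4/3}\subset H^{-3/4}$.

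Fix an even $\varphi\in C_c^\infty(\R)$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $L,M,N$ denote dyadic numbers. Let $Q_{\le M}$ be the multiplier in time with symbol $\varphi(\tau/M)$, and
\[
f_{\le M}:=Q_{\le M}f,\qquad f_{>M}:=f-f_{\le M},\qquad f_M:=Q_Mf:=f_{\le M}-f_{\le M/2}.
\]

We use the following Strichartz estimate. It is proved in \cite{Kap,MSS} without boundary and in \cite{SS} for strictly concave boundaries; see also \cite[Section 1]{BSS}.

\begin{prop}\label{Prop:Strich}
If $\Box u=F$ on $[0,1]\times\Omega$ with Dirichlet conditions, then
\[
\|u\|_{L^4([0,1]\times\Omega)}+\sup_{0\le t\le1}\|u[t]\|_{\cH^{1/2}}\lesssim\|u[0]\|_{\cH^{1/2}}+\|F\|_{L^{4/3}([0,1]\times\Omega)} .
\]
\end{prop}

On longer intervals the constant grows polynomially with the length, since the free evolution grows at most linearly in $\cH^{1/2}$.

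Call $h:\Omega\to\R$ \emph{admissible} if it is locally Lipschitz and $|\nabla h|\le1$. The \emph{flux norm} of a space-time function is
\[
\|g\|_\cF:=\sup_{h\text{ admissible}}\Big(\int_\Omega|g(h(x),x)|^4\,dx\Big)^{1/4}.
\]
It dominates $\|g\|_{L^\infty_tL^4_x}$. By Fubini's theorem and Bernstein's inequality in $t$, for admissible $h$,
\begin{gather}
\iint|k(t-h(x))|\,|g|^4\,dx\,dt\le\|k\|_{L^1(\R)}\|g\|_\cF^4,\label{Eqn:Slab}\\
\|g_{\le M}\|_\cF+\|g_M\|_\cF\lesssim M^{1/4}\|g\|_{L^4}.\label{Eqn:Bern}
\end{gather}
For a small $\epsilon>0$ we define
\[
\|\phi\|_{X_M}:=M^{-\frac12}\|\phi\|_{L^4}+M^{-\frac14-\epsilon}\sup_{\|g\|_\cF\le1}\|g\phi\|_{L^2},\qquad
\|F\|_{Y_M}:=\sup_{\|\phi\|_{X_M}\le1}\iint|F\phi| .
\]
The norms $\cF$, $X_M$, $Y_M$ are monotone in the absolute value and invariant under time translation. In particular the $Q_{\le L}$ are uniformly bounded on them. H\"older's inequality gives $\|F\|_{Y_M}\le M^{1/2}\|F\|_{L^{4/3}}$ and
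\begin{equation}\label{Eqn:Tri}
\|g_1g_2\phi\|_{Y_M}\le\min\big(M^{\frac12+2\epsilon}\|g_1\|_\cF\|g_2\|_\cF,\ M\|g_1\|_{L^4}\|g_2\|_{L^4}\big)\|\phi\|_{X_M}.
\end{equation}
If $\phi$ has time frequencies $|\tau|\lesssim M$, the Bernstein and Sobolev inequalities give
\begin{equation}\label{Eqn:Sob}
\|\phi\|_{X_M}\lesssim M^{-1/4}\|\phi\|_{L^2_tH^{3/4}} .
\end{equation}

\section{General strategy}\label{Sec:Strategy}

Fix $s\in(\frac12,1)$ and $B,T\ge1$, and set
\[
\rho:=s-\tfrac12,\qquad\gamma:=\tfrac25\rho,\qquad\epsilon:=\tfrac1{20}\rho .
\]
In this section and in Sections \ref{Sec:Prelim} and \ref{Sec:Global}, implicit constants are at most $(2+B+T)^{C}$ with $C=C(s,\Omega)$. They never depend on $N$.

Choose even smooth functions $\sigma,\zeta:\R\to[0,1]$, nonincreasing on $[0,\infty)$, whose derivatives are bounded uniformly in $T$. We ask that $\sigma=1$ on $[0,T]$, $\sigma=0$ on $[T+1,\infty)$, $\zeta=1$ on $[0,T+2]$ and $\zeta=0$ on $[T+3,\infty)$. Given real data
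\begin{equation}\label{Eqn:Data}
(u_0,u_1)\in\cH^1,\qquad\|(u_0,u_1)\|_{\cH^s}\le B,
\end{equation}
let $u$ solve
\[
\Box u=-F,\qquad F:=\sigma^4u^3 .
\]
This problem is locally well-posed in $\cH^1$ because $H^1\subset L^6$. It is globally well-posed because the energy, with potential term $\frac14\sigma^4u^4$, is nonincreasing in $|t|$. On $[-T,T]$, $u$ solves \eqref{Eqn:NLW}. The function $U:=\zeta u$ satisfies
\begin{equation}\label{Eqn:U}
\Box U=-F+G,\qquad F=\sigma^4U^3,\qquad G:=2\partial_t(\zeta'u)-\zeta''u .
\end{equation}
Our bootstrap quantity is
\[
\Theta(u):=N^{\gamma-\frac14}\|\sigma U_{\le N}\|_\cF+\sup_{M>N}M^\gamma\|U_M\|_{L^4}.
\]

\begin{prop}\label{Prop:Boot}
There is $C_1=C_1(s,\Omega)$ with the following property. If $N\ge(2+B+T)^{C_1}$, \eqref{Eqn:Data} holds and $\Theta(u)\le1$, then $\Theta(u)\le\frac12$ and
\begin{equation}\label{Eqn:Apriori}
\|U\|_{L^4}+\sup_{|t|\le T}\|(u-u_l)[t]\|_{\cH^{s+\rho/10}}\lesssim N^2 .
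\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{Thm:Main}, assuming Proposition \ref{Prop:Boot}]
Take the least dyadic $N$ allowed. By \eqref{Eqn:Bern} and Lemma \ref{Lem:Inhom} below, $\Theta$ is a seminorm bounded by a multiple of $\|U\|_{H^1(\R\times\Omega)}+\|\Box U\|_{L^2}$. Hence it is continuous along the solutions with data $\theta(u_0,u_1)$, $0\le\theta\le1$. It vanishes at $\theta=0$. So \eqref{Eqn:Apriori} holds for all data satisfying \eqref{Eqn:Data}.

Let $u,u'$ be two solutions of \eqref{Eqn:NLW} with norms at most $A$ in $L^4([-T,T]\times\Omega)$. Applying Proposition \ref{Prop:Strich} on subintervals where these norms are small gives
\[
\|u-u'\|_{L^4([-T,T]\times\Omega)}+\sup_{|t|\le T}\|(u-u')[t]\|_{\cH^{1/2}}\le C(A,T)\|(u-u')[0]\|_{\cH^{1/2}} .
\]
This proves uniqueness. Given data in $\cH^s$, it also shows that the solutions with data $1_{[0,n]}(D)(u_0,u_1)$ converge to a solution on $[-T,T]$. By \eqref{Eqn:Apriori} their nonlinear parts are bounded in $\cH^{s+\rho/10}$, so by interpolation they converge in $C([-T,T];\cH^s)$. The same interpolation gives the continuous dependence. The polynomial bound follows from \eqref{Eqn:Apriori} and the choice of $N$.
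\end{proof}

The proof of Proposition \ref{Prop:Boot} has three steps. We bound the mollified energy at time $0$, we prove dispersive bounds for the high frequencies, and we bound the variation of the mollified energy between $\{t=0\}$ and any admissible graph.

\section{The flux bound and the dispersive bounds}\label{Sec:Bounds}

\subsection{Free waves}

\begin{prop}\label{Prop:Flux}
Let $\epsilon>0$ and $M\ge1$. If $f$ has spectrum in $[0,M]$, then
\[
\|g\,e^{\pm itD}f\|_{L^2([0,1]\times\Omega)}\lesssim_\epsilon M^{\frac14+\epsilon}\|g\|_\cF\|f\|_{L^2}.
\]
\end{prop}

We first record a standard consequence, valid on any $\Omega$ for which Proposition \ref{Prop:Flux} holds. Let $K\ge1$ and $k\in\R$. If $\phi$ has joint spectrum in $\{\lambda\le16M,\ |\pm\tau-\lambda-k|\le K\}$, then
\begin{equation}\label{Eqn:Transfer}
\|\phi\|_{X_M}\lesssim K^{1/2}\|\phi\|_{L^2}.
\end{equation}
Indeed, for $K=1$ write $\phi(t)=e^{\pm it(D+k)}a(t)$, where $\|a'\|_{L^2}\le\|a\|_{L^2}=\|\phi\|_{L^2}$. On $[j,j+1]$ use $a(t)=a(j)+\int_j^ta'$, Minkowski's inequality, and Propositions \ref{Prop:Strich} and \ref{Prop:Flux}. Then sum the squares over $j\in\mathbb Z$. For general $K$, split into $O(K)$ unit strips and use the Cauchy--Schwarz inequality.

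To prove Proposition \ref{Prop:Flux}, we may take the sign $+$ and $g\ge0$ bounded with $\|g\|_\cF\le1$. Bounded $M$ is covered by $H^{3/4}\subset L^4$. By dyadic summation we may therefore assume that $f$ has spectrum in $[M/2,M]$, with $M$ large.

\begin{proof}[Proof of Proposition \ref{Prop:Flux} when $\Omega=\cM$]
Let $\psi\in C_c^\infty(0,\infty)$ equal $1$ on $[\frac12,1]$, with $0\le\psi\le1$. Let $\mathcal K(t,x,x')$ be the kernel of $e^{itD}\psi(D/M)^2$, and $d=d(x,x')$ the distance. For a small fixed $t_0>0$ we have the classical bound
\begin{equation}\label{Eqn:Kernel}
|\mathcal K(t,x,x')|\lesssim M^3\jb{Mt}^{-1}\jb{M(|t|-d)}^{-2},\qquad|t|\le t_0 .
\end{equation}
We recall why. The operator is the convolution in time of $\sin(tD)/D$ with $M^2k_0(Mt)$, where $k_0$ is Schwartz and has mean zero. For $0<t\le3t_0$ the kernel of $\sin(tD)/D$ is $a(x,x')d^{-1}\delta(t-d)+b(t,x,x')1_{t>d}$, with $a,b$ smooth \cite[Chapter 4]{Fri}, and it is odd in $t$. The first term contributes $aM^2d^{-1}\big(k_0(M(t-d))-k_0(M(t+d))\big)$, which obeys \eqref{Eqn:Kernel}. After an integration by parts, the second contributes $O(1+M\jb{M(|t|-d)}^{-2})$. The times beyond $2t_0$, cut off smoothly, contribute $O(1)$. These last two terms obey \eqref{Eqn:Kernel} when $\cM$ is compact, and are absent on $\R^3$.

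Split $[-t_0,t_0]$ into $O(\log M)$ regions, on each of which $|t|+M^{-1}\sim\theta$ for some $\theta$. Let $\mathcal K_\theta$ be the restriction of $\mathcal K$ to such a region, and $T_\theta$ the space-time operator with kernel $\mathcal K_\theta(t-t',x,x')$. Since $e^{itD}$ is unitary,
\[
\|T_\theta\|_{L^2\to L^2}\lesssim\theta .
\]
The functions $x'\mapsto t\pm d(x,x')$ are admissible. So \eqref{Eqn:Kernel} and \eqref{Eqn:Slab} give
\[
\sup_{t,x}\iint|\mathcal K_\theta(t-t',x,x')|\,g^4(t',x')\,dx'dt'\lesssim M/\theta,
\]
and likewise with the two points exchanged. In $\jb{g^2T_\theta g^2f_1,f_2}$, pair $g^2(t',x')$ with $f_2(t,x)$ and $g^2(t,x)$ with $f_1(t',x')$. The Cauchy--Schwarz inequality then yields
\[
\|g^2T_\theta g^2\|_{L^2\to L^2}\lesssim M/\theta .
\]
We apply the three lines theorem to $g^zT_\theta g^z$, $0\le\re z\le2$, in the manner of \cite{FS}. It gives $\|gT_\theta g\|_{L^2\to L^2}\lesssim M^{1/2}$ for every $\theta$. Summing over the regions and using $TT^*$, we get the claim on $[0,t_0]$ with the constant $M^{1/4}(\log M)^{1/2}$. Finitely many translates cover $[0,1]$.
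\end{proof}

For the general case we need the following statement, which is proved in the Appendix.

\begin{prop}\label{Prop:Pair}
Let $\tau$ be large and $1\le K\le\tau/4$. Let $w$ be in the domain of the Dirichlet Laplacian on $\Omega$, and $\phi\in H^2(\cM)$. Assume that
\[
\|(\Delta+\tau^2)w\|_{L^2(\Omega)}\lesssim\tau\|w\|_{L^2(\Omega)},\qquad\|(\Delta+\tau^2)\phi\|_{L^2(\cM)}\lesssim K\tau\|\phi\|_{L^2(\cM)} .
\]
Then $\|\partial_rw\|_{L^2(\partial\Omega)}\lesssim\tau\|w\|_{L^2(\Omega)}$ and, for every $\epsilon>0$,
\[
\Big|\int_{\partial\Omega}\partial_rw\,\bar\phi\Big|\lesssim_\epsilon\tau^{1+\epsilon}K^{1/2}\|w\|_{L^2(\Omega)}\|\phi\|_{L^2(\cM)} .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{Prop:Flux} when $\partial\Omega\neq\emptyset$]
Extend $g$ by zero; its flux norm on $\cM$ is at most $1$. Take a Schwartz function $\eta$ with $|\eta|\ge1$ on $[0,1]$ and $\hat\eta$ supported in $[-1,1]$. Let $W$ be the extension by zero of $\eta(t)e^{itD}f$. Its Fourier transform in time, $w=w(\tau)$, vanishes unless $M/2-1\le\tau\le M+1$. On $\Omega$ it equals $\hat\eta(\tau-D)f$, so it satisfies the hypothesis of Proposition \ref{Prop:Pair}. For $\phi\in H^1(\cM)$, Green's formula gives
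\begin{equation}\label{Eqn:Green}
|\jb{w,(\Delta+\tau^2)\phi}_\cM|\lesssim\tau\|w\|_{L^2}\|\phi\|_{L^2}+\Big|\int_{\partial\Omega}\partial_rw\,\bar\phi\Big| .
\end{equation}

Using the spectral projections of $\tD$, write $w=\sum_Kz_K+z_\infty$ with $K$ dyadic, $1\le K\le M/16$. Here $z_1$ corresponds to $|\tD-\tau|\le1$, $z_K$ to $K/2<|\tD-\tau|\le K$, and $z_\infty$ to the rest. Let $W_K$, $W_\infty$ be the corresponding parts of $W$.

For $K\ge2$ take $\phi=(\tau^2-\tD^2)^{-1}z_K$, so that $\|\phi\|_{L^2}\sim(K\tau)^{-1}\|z_K\|_{L^2}$. The left side of \eqref{Eqn:Green} is $\|z_K\|_{L^2}^2$. Proposition \ref{Prop:Pair} therefore gives
\[
\|z_K\|_{L^2}\lesssim M^\epsilon K^{-1/2}\|w\|_{L^2},
\]
which is trivial for $K=1$. By Plancherel's theorem and \eqref{Eqn:Transfer} on $\cM$, we get $\|gW_K\|_{L^2}\lesssim M^{\frac14+2\epsilon}\|f\|_{L^2}$.

For $z_\infty$ take $\phi=(\tau^2-\tD^2)^{-1}(\tau+\tD)^2z_\infty$. Then $\|(\tau+\tD)\phi\|_{L^2}\sim\|(\tau+\tD)z_\infty\|_{L^2}$, and the trace inequality gives $\|\phi\|_{L^2(\partial\Omega)}\lesssim\tau^{-1/2}\|(\tau+\tD)\phi\|_{L^2}$. So \eqref{Eqn:Green} and the bound on $\partial_rw$ give $\|(\tau+\tD)z_\infty\|_{L^2}\lesssim\tau^{1/2}\|w\|_{L^2}$. Hence
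\[
\|gW_\infty\|_{L^2}\lesssim\|W_\infty\|_{L^2_tH^{3/4}(\cM)}\lesssim M^{1/4}\|f\|_{L^2}.
\]
There are $O(\log M)$ pieces and $\epsilon$ is arbitrary, so the proof is complete.
\end{proof}

\subsection{Forced waves}

\begin{lem}\label{Lem:Inhom}
Let $M\ge2$. Suppose that $\phi\in L^2_tH^1$ has time frequencies in $M/2\le|\tau|\le2M$, and that $\Box\phi=F_1+F_2$ with $F_1,F_2\in L^2$. Then
\[
\|\phi\|_{X_M}\lesssim\|\phi\|_{L^2}+M^{-1}\|F_1\|_{L^2}+M^{-1}\log M\,\|F_2\|_{Y_M}.
\]
\end{lem}

\begin{proof}
Let $\Pi_k$ project onto $\{\lambda\le4M,\ k\le|\tau|-\lambda<k+1\}$. By \eqref{Eqn:Transfer} and its dual,
\[
\|\Pi_k\phi\|_{X_M}\lesssim\|\Pi_k\phi\|_{L^2},\qquad\|\Pi_kF_2\|_{L^2}\lesssim\|F_2\|_{Y_M}.
\]
Only $|k|\lesssim M$ contribute to $\phi$. For $|k|\ge2$ we have $\|\Pi_k\phi\|_{L^2}\lesssim(|k|M)^{-1}\|\Pi_k(F_1+F_2)\|_{L^2}$. Summing in $k$, with the Cauchy--Schwarz inequality for $F_1$, proves the bound for $1_{[0,4M]}(D)\phi$.

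The remainder $\phi'$ satisfies $\|\phi'\|_{X_M}\lesssim M^{-1/2}\|D\phi'\|_{L^2}$ by \eqref{Eqn:Sob}. Since $\Box$ is elliptic on its joint spectrum,
\[
\|D\phi'\|_{L^2}^2\lesssim|\jb{F_1+F_2,\phi'}|\lesssim\big(M^{-1}\|F_1\|_{L^2}+M^{-1/2}\|F_2\|_{Y_M}\big)\|D\phi'\|_{L^2}.
\]
This gives the bound for $\phi'$.
\end{proof}

\section{Preliminaries}\label{Sec:Prelim}

From now on we work under the hypotheses of Proposition \ref{Prop:Boot}. We set
\[
v:=U_{\le N},\qquad w:=U_{>N},\qquad\ts:=\sigma+N^{-1},
\]
and define the mollified energy
\[
E(t):=\int_\Omega\mathsf e\,dx,\qquad\mathsf e:=\tfrac12(\partial_tv)^2+\tfrac12|\nabla v|^2+\tfrac14\sigma^4v^4 .
\]
Let $j_0:=\lceil2/\gamma\rceil$ and $N_0:=2^{-10(j_0+1)}N$. Note that $N_0\sim N$.

\subsection{First consequences of the bootstrap assumption}

\begin{lem}\label{Lem:Crude}
We have
\begin{equation}\label{Eqn:Crude}
\|F\|_{L^{4/3}}+\|U\|_{L^4}+\sup_{t\in\R}\jb{t}^{-1}\|u[t]\|_{\cH^{1/2}}\lesssim N^{3/4},
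\end{equation}
and, for $L\ge2^{-10}N_0$,
\begin{equation}\label{Eqn:Low}
\|\ts U_{\le L}\|_\cF+L^{-1}\|\ts\,\partial_tU_{\le L}\|_\cF\lesssim L^{\frac14-\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Since $\Theta(u)\le1$, we have $\|\sigma U\|_{L^4}\lesssim\|\sigma v\|_\cF+\|w\|_{L^4}\lesssim N^{1/4}$. So \eqref{Eqn:Crude} follows from Proposition \ref{Prop:Strich}. Then \eqref{Eqn:Bern} gives $\|v\|_\cF\lesssim N$, whence $\|\ts v\|_\cF\lesssim N^{\frac14-\gamma}$. For $M>N$, \eqref{Eqn:Bern} gives $\|U_M\|_\cF\lesssim M^{\frac14-\gamma}$. This bounds the first term of \eqref{Eqn:Low} when $L\ge N$.

Next observe that
\begin{equation}\label{Eqn:Slow}
\ts(t)\lesssim\jb{N(t-t')}\,\ts(t').
\end{equation}
Hence convolution with $Lk(Lt)$, for $k$ Schwartz and $L\gtrsim N$, is bounded for the norms $\|\ts\,\cdot\|_\cF$ and $\|\ts^{-1}\cdot\|_{Y_M}$. We conclude by writing $U_{\le L}=Q_{\le L}v$ for $L<N$, and $\partial_tU_{\le L}=\partial_tQ_{\le2L}U_{\le L}$.
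\end{proof}

\subsection{The initial mollified energy}

\begin{prop}\label{Prop:Init}
$E(0)\lesssim N^{2(1-s)}$.
\end{prop}

\begin{proof}
Let $k$ be $\zeta$ times the kernel of $Q_{\le N}$, so that $|k^{(j)}(t)|\lesssim_jN^{1+j}\jb{Nt}^{-10}$. Then $v[0]=\int k(t)u[t]\,dt$, up to a term in $\partial_tv(0)$ that involves $\zeta'$ and is $O(1)$ in $L^2$ by \eqref{Eqn:Crude}. Since $|\hat k(\lambda)|\lesssim\jb{\lambda/N}^{-2}$, the contribution of $u_l$ has $\cH^a$ norm $\lesssim1+N^{a-s}$ for $0\le a\le1$.

The contribution $(v_0,v_1)$ of $u-u_l$ is $-\int(\mathfrak a,\mathfrak b)(t',D)F(t')\,dt'$, where
\[
(\mathfrak a,\mathfrak b)(t',\lambda):=\int_{t'}^{\pm\infty}k(t)\Big(\frac{\sin((t-t')\lambda)}{\lambda},\ \cos((t-t')\lambda)\Big)dt
\]
and $\pm$ is the sign of $t'$. Estimating directly if $\lambda\le N$, and integrating by parts if $\lambda>N$, we get
\[
N\jb{\lambda/N}|\mathfrak a|+|\mathfrak b|\lesssim\jb{Nt'}^{-2}\jb{\lambda/N}^{-1}.
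\]
Also $\|F(t)\|_{L^{4/3}}\lesssim N^{\frac34-3\gamma}+\|w(t)\|_{L^4}^3$ and $\|w\|_{L^4}\lesssim N^{-\gamma}$. Since $L^{4/3}\subset H^{-3/4}$ and $3\gamma>\rho$,
\[
N\|\jb{D/N}v_0\|_{L^2}+\|v_1\|_{L^2}\lesssim N^{\frac34}\int\jb{Nt}^{-2}\|F(t)\|_{L^{4/3}}\,dt\lesssim N^{\frac12-3\gamma}\le N^{1-s}.
\]
Altogether $\|v[0]\|_{\cH^1}\lesssim N^{1-s}$ and $\|v(0)\|_{L^4}\lesssim\|v(0)\|_{H^{3/4}}\lesssim1+N^{\frac34-s}$. The claim follows because $3-4s\le2-2s$.
\end{proof}

\section{Global existence for $s>\frac12$}\label{Sec:Global}

\subsection{Boundedness of the high frequencies}

Define
\[
\xi_L:=1+\sup_{M\ge L}M^s\|U_M\|_{X_M}.
\]
This is finite by Lemma \ref{Lem:Inhom}, since $U\in H^1(\R\times\Omega)$ and $\Box U\in L^2$. For $M'\gtrsim M$ we have $\|\cdot\|_{X_M}\lesssim(M'/M)^{1/2}\|\cdot\|_{X_{M'}}$. As $s>\frac12$, it follows that
\begin{equation}\label{Eqn:Sum}
\sum_{M'>L}\|U_{M'}\|_{X_M}\lesssim M^{-s}\xi_L,\qquad L=2^{-10}M .
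\end{equation}

\begin{prop}\label{Prop:High}
We have $\xi_{2^{-10}N}\lesssim1$. Moreover, for $M\ge N$,
\begin{equation}\label{Eqn:Smooth}
\sup_{t\in\R}\|1_{[M/16,16M]}(D)(u-u_l)[t]\|_{\cH^0}\lesssim M^{-s-\rho/5}.
\end{equation}
\end{prop}

\begin{proof}
Let $M\ge N_0$, $L:=2^{-10}M$ and $P:=1_{[M/16,16M]}(D)$.

\emph{Step 1: the nonlinearity.} Write $F=F^{lo}+F^{hi}$ with $F^{lo}:=(\sigma^4)_{\le L}(U_{\le L})^3$. The time frequencies of $F^{lo}$ satisfy $|\tau|\le M/128$. By \eqref{Eqn:Slow}, $|(\sigma^4)_{\le L}|\lesssim\ts^4$. So \eqref{Eqn:Low} gives
\begin{equation}\label{Eqn:Flo}
\|F^{lo}\|_{L^\infty_tL^{4/3}_x}\lesssim M^{\frac34-3\gamma}.
\end{equation}
We have $F^{hi}=\sigma^4(U^3-(U_{\le L})^3)+(\sigma^4)_{>L}(U_{\le L})^3$. With $M^*:=\max(M,N)$,
\[
\ts^{-1}\sigma^4|U^3-(U_{\le L})^3|\lesssim\big((\sigma U_{\le L})^2+(\sigma U_{\le M^*})^2+(U_{>M^*})^2\big)|U_{>L}| .
\]
The first two factors in the parentheses are controlled by \eqref{Eqn:Low}, and $\|U_{>M^*}\|_{L^4}\lesssim M^{-\gamma}$. The remaining term of $F^{hi}$ is negligible by \eqref{Eqn:Crude}, since $(\sigma^4)_{>L}=O(M^{-10})$. Thus \eqref{Eqn:Tri} and \eqref{Eqn:Sum} give
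\begin{equation}\label{Eqn:Fhi}
\|F^{hi}\|_{Y_M}\lesssim\|\ts^{-1}F^{hi}\|_{Y_M}\lesssim M^{1-s-2\gamma+2\epsilon}\xi_L .
\end{equation}

\emph{Step 2: the part $Pu$.} Let $|t|\le T+1$. By Propositions \ref{Prop:Strich} and \ref{Prop:Flux} and duality,
\[
\Big\|\int_0^te^{\pm it'D}PF^{hi}(t')\,dt'\Big\|_{L^2}\lesssim\|F^{hi}\|_{Y_M}.
\]
The same integral for $F^{lo}$ equals $e^{\pm itD}\Psi(t)-\Psi(0)$, where
\[
\Psi:=\sum_{j\ge0}(\pm iD)^{-j-1}(-\partial_t)^jPF^{lo}.
\]
By Bernstein's inequality in $t$ the series converges geometrically, and
\[
\|\Psi\|_{L^\infty_tL^2_x}\lesssim M^{-1}\|PF^{lo}\|_{L^\infty_tL^2_x}\lesssim M^{-\frac14}\|F^{lo}\|_{L^\infty_tL^{4/3}_x}.
\]
For $|t|\ge T+1$ the evolution is free. Hence \eqref{Eqn:Flo} and \eqref{Eqn:Fhi} give
\begin{equation}\label{Eqn:Pu}
\sup_{t\in\R}\|P(u-u_l)[t]\|_{\cH^0}\lesssim M^{-s}\big(M^{-\gamma}\xi_L+M^{-\rho/5}\big).
\end{equation}

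\emph{Step 3: the part $(1-P)u$.} Let $\widetilde Q:=Q_{\le4M}-Q_{\le M/8}$. On the joint spectrum of $\widetilde Q(1-P)u$ we have $|\tau^2-\lambda^2|\gtrsim M^2+\lambda^2$. Since $\widetilde QF=\widetilde QF^{hi}$, the equation and the dual of \eqref{Eqn:Sob} give
\[
\|\widetilde Q(1-P)u\|_{L^2}\lesssim M^{-\frac54}\|\widetilde QF^{hi}\|_{L^2_tH^{-3/4}}\lesssim M^{-\frac32}\|F^{hi}\|_{Y_M}.
\]
Let $\zeta_1\in\{\zeta,\zeta',\zeta''\}$. In $Q_M\big(\zeta_1(1-\widetilde Q)(1-P)u\big)$ we may replace $\zeta_1$ by $(\zeta_1)_{>M/16}$, which is $O(M^{-10}\jb{t}^{-2})$. By \eqref{Eqn:Crude} this term is $O(M^{-9})$ in $L^2$. Combining these bounds with \eqref{Eqn:Pu} and $\|Pu_l(t)\|_{L^2}\lesssim M^{-s}$, we obtain
\[
\|Q_M(\zeta_1u)\|_{L^2}\lesssim M^{-s}(1+M^{-\gamma}\xi_L).
\]

\emph{Step 4: induction on the frequency.} Apply Lemma \ref{Lem:Inhom} to $U_M$, using \eqref{Eqn:U}, with $F_1=G_M$ and $F_2=-Q_MF^{hi}$. By Step 3 and \eqref{Eqn:Fhi}, $M^s\|U_M\|_{X_M}\lesssim1+M^{-\gamma}\xi_L$. Therefore
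\begin{equation}\label{Eqn:Rec}
\xi_M\lesssim1+N^{-\gamma}\xi_{2^{-10}M},\qquad M\ge N_0 .
\end{equation}
On the other hand, Lemma \ref{Lem:Inhom} and \eqref{Eqn:Crude} give $\|U_M\|_{X_M}\lesssim N^{3/4}$ for all $M\ge2$. So $\xi_{2^{-10}N_0}\lesssim N^2+\xi_{N_0}$. Since $\xi_{N_0}$ is finite and $N$ is large, \eqref{Eqn:Rec} at $M=N_0$ gives $\xi_{N_0}\lesssim N^2$. Applying \eqref{Eqn:Rec} $j_0$ more times gives $\xi_{2^{-10}N}\lesssim1$. Now \eqref{Eqn:Smooth} follows from \eqref{Eqn:Pu}.
\end{proof}

\subsection{Variation of the mollified energy}

\begin{prop}\label{Prop:Var}
$\|\sigma v\|_\cF^4\lesssim N^{2(1-s)}$.
\end{prop}

\begin{proof}
Let $h$ be admissible. By the symmetry $t\to-t$ and the support of $\sigma$, we may replace $h$ by $\min(\max(h,0),T+1)$. The function $v$ is smooth in $t$ with values in the domain of the Dirichlet Laplacian, and
\[
\Box v+\sigma^4v^3=\cR+G_{\le N},\qquad\cR:=F_{>N}-\sigma^4(U^3-v^3).
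\]
Hence
\[
\partial_t\mathsf e-\operatorname{div}(\partial_tv\,\nabla v)=\partial_tv\,(\cR+G_{\le N})+\sigma^3\sigma'v^4 .
\]
We integrate over $\Sigma:=\{0<t<h(x)\}$. There is no lateral boundary term, and $\sigma'\le0$ on $\Sigma$. On the graph of $h$ we get the density $\mathsf e+\partial_tv\,\nabla v\cdot\nabla h$, which is at least $\frac14\sigma^4v^4$. Since $G$ vanishes for $|t|<T+2$, \eqref{Eqn:Crude} shows that $G_{\le N}$ contributes $O(1)$. Thus
\[
\int_\Omega(\sigma v)^4(h(x),x)\,dx\lesssim E(0)+1+\Big|\iint_\Sigma\partial_tv\,\cR\Big| .
\]
By Proposition \ref{Prop:Init}, it remains to bound the last term.

Let $L:=2^{-10}N$, $\ell:=U_{\le L}$, $b:=v-\ell$, and
\[
g:=\ts\big(|v|+|\ell|+N^{-1}|\partial_tv|+N^{-1}|\partial_t\ell|\big).
\]
By \eqref{Eqn:Low}, \eqref{Eqn:Sum} and Proposition \ref{Prop:High},
\[
\|g\|_\cF\lesssim N^{\frac14-\gamma},\qquad\|w\|_{X_N}+\|b\|_{X_N}+N^{-1}\|\partial_tb\|_{X_N}\lesssim N^{-s}.
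\]
Write $\cR=\cR_1+\cR_2+\cR_3$, where
\begin{align*}
\cR_1&:=F_{>N}-3(\sigma^4)_{\le L}\,\ell^2w,\\
\cR_2&:=-\sigma^4\big(3(v+\ell)b+3vw+w^2\big)w,\\
\cR_3&:=-3(\sigma^4)_{>L}\,\ell^2w .
\end{align*}
The contribution of $\cR_3$ is $O(1)$ by \eqref{Eqn:Crude}. Next,
\[
|\partial_tv\,\cR_2|\lesssim Ng^2(|b|+|w|)|w|+Ng|w|^3 .
\]
By the definition of $X_N$, the integral of this is
\[
\lesssim N^{2-2s}\big(N^{-2\gamma+2\epsilon}+N^{-\rho-\gamma+\epsilon}\big)\lesssim N^{2-2s}.
\]

We turn to $\cR_1$. With $F^{hi}$ defined as above for $M=N$, we have $F_{>N}=(F^{hi})_{>N}$. So \eqref{Eqn:Fhi}, \eqref{Eqn:Slow} and \eqref{Eqn:Tri} give
\[
\|\ts^{-1}\cR_1\|_{Y_N}\lesssim N^{1-s-2\gamma+2\epsilon}.
\]
In particular $\iint|\partial_tb\,\cR_1|\lesssim N^{2-2s}$.

The product $\partial_t\ell\,\cR_1$ has time frequencies $|\tau|\ge N/2$. It is therefore the time derivative of its convolution with the function $k$ defined by $\hat k(\tau)=(1-\varphi(4\tau/N))/(i\tau)$, and $|k(t)|\lesssim\jb{Nt}^{-2}$. Integrating in $t$ from $0$ to $h(x)$, we get
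\[
\Big|\iint_\Sigma\partial_t\ell\,\cR_1\Big|\lesssim N\sum_{h'\in\{0,h\}}\big\|\jb{N(t-h'(x))}^{-2}g\big\|_{X_N}\|\ts^{-1}\cR_1\|_{Y_N}.
\]
By \eqref{Eqn:Slab}, $\|\jb{N(t-h')}^{-1}g'\|_{L^4}\lesssim N^{-1/4}\|g'\|_\cF$ for any $g'$. With H\"older's inequality, this shows that the $X_N$ norm above is $\lesssim N^{-3/4}\|g\|_\cF\lesssim N^{-\frac12-\gamma}$. The last display is thus
\[
\lesssim N^{\frac32-s-3\gamma+2\epsilon}=N^{2-2s}N^{-\rho/10},
\]
which completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Boot}}

By Proposition \ref{Prop:Var}, $\|\sigma v\|_\cF\lesssim N^{\frac14-\frac\rho2}$. By Proposition \ref{Prop:High}, $\|U_M\|_{L^4}\lesssim M^{-\rho}$ for $M>N$. Hence $\Theta(u)\lesssim N^{-\rho/10}$, and so $\Theta(u)\le\frac12$ if $C_1$ is large enough. The bound \eqref{Eqn:Apriori} follows from \eqref{Eqn:Crude} for $\|U\|_{L^4}$ and for the spectrum below $N$, and from \eqref{Eqn:Smooth} for the spectrum above $N$. \qed

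\appendix
\section{Estimates near the boundary}

We prove Proposition \ref{Prop:Pair}. Trace estimates of the kind in Lemma \ref{Lem:Trace} go back to Tataru \cite{Tat}; see also \cite{Gal}. Lemma \ref{Lem:Collar} is a version, with a loss $\tau^\epsilon$, of the collar estimates of Ivanovici \cite{Iva} and Blair \cite{Bla}. We give direct proofs in the form that we need.

Multiplying the metric by a constant, we may assume that the normal coordinates are defined for $|r|\le2$. Let $\phi$ be a function on $\cM$, or a function on $\Omega$ that vanishes on $\partial\Omega$ (the \emph{Dirichlet case}, in which $r$ is restricted to $r\ge0$). Assume that
\[
\|\phi\|_{L^2}\le1,\qquad\|(\Delta+\tau^2)\phi\|_{L^2}\lesssim K\tau,\qquad1\le K\le\tau/4 .
\]
By elliptic regularity, the derivatives of $\phi$ of order $j\le2$ are $O(\tau^j)$ in $L^2$. Below, $\|\cdot\|$ and $\jb{\cdot,\cdot}$ refer to $L^2(\partial\Omega)$, and a prime denotes $\partial_r$. Set
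\[
\fm(\delta):=\int_{|r|\le\delta}\|\phi(r)\|^2dr\lesssim1,\qquad S(\delta):=K+\delta^{-1/2}\fm(\delta).
\]

\subsection{Localization near the glancing set}

Let $A(r)$ be the operator on $L^2(\partial\Omega)$ with quadratic form $\int_{\partial\Omega}(|dW|_{\kappa_r}^2+|W|^2)$, the measure being that of $\kappa_0$. Put
\[
R(r):=\tau^2-A(r),\qquad\Lambda:=A(0)^{1/2},\qquad\nu:=1-\Lambda/\tau\le1 .
\]
Since $\Delta-(\partial_r^2-A(r))$ has order one, $\phi''+R\phi$ is $O(K\tau)$ in $L^2$.

Let $W=\psi(\nu/\delta)\phi$, where $0<\delta\le1$ and $\psi$ is a constant plus a function in a fixed bounded subset of $C_c^\infty$. We claim that
\begin{equation}\label{Eqn:W}
W''+RW=f,\qquad\|f\|_{L^2(|r|\le\delta')}\lesssim K\tau+\tau\delta'/\delta\qquad(\delta'\le1).
\end{equation}
To see this, write $A(r)-A(0)=rA_1(r)$, with $A_1$ of order two. The operator $\Lambda$ is pseudodifferential of order one \cite{See}, so $[\Lambda,A_1\Lambda^{-2}]$ is bounded on $L^2(\partial\Omega)$. Hence $[e^{it\Lambda},A_1\Lambda^{-2}]=O(|t|)$, and Fourier inversion gives $[\psi(\nu/\delta),A_1\Lambda^{-2}]=O((\tau\delta)^{-1})$. Since $\Lambda^2\phi=O(\tau^2)$ in $L^2$, \eqref{Eqn:W} follows.

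Define the functions of $r$
\[
m:=\|W\|^2,\quad n:=\|W'\|^2,\quad p:=\jb{RW,W},\quad q:=\jb{R'W,W},\quad e:=n+p .
\]
They satisfy
\begin{equation}\label{Eqn:Id}
e'=q+2\re\jb{f,W'},\qquad\tfrac12m''=n-p+\re\jb{f,W}.
\end{equation}
In the Dirichlet case, $m(0)=m'(0)=0$ and $e(0)=n(0)$.

Let $\delta_*\le\frac12$ be the least dyadic number $\ge\max(\tau^{-2/3},K/\tau)$. From now on $\delta$ is dyadic and $\delta_*\le\delta\le1$. With $\mu:=\tau\delta^{1/2}$ we have
\begin{equation}\label{Eqn:Mu}
\delta^{-1}\le\mu,\qquad K\tau\le\mu^2,\qquad\tau\le\mu^2\delta^{1/2}.
\end{equation}
Let $\Pi_{\le\delta}:=\varphi(\nu/\delta)$. We decompose the identity as $\sum_\delta\Pi_\delta$, where $\Pi_{\delta_*}:=\Pi_{\le\delta_*}$, $\Pi_1:=1-\Pi_{\le1/2}$, and $\Pi_\delta:=\Pi_{\le\delta}-\Pi_{\le\delta/2}$ otherwise.

\subsection{Traces}

\begin{lem}\label{Lem:Trace}
There is $c>0$ such that
\[
\|\Pi_\delta\phi(r)\|^2\lesssim\delta^{-1/2}S(\delta)\qquad\text{for }|r|\le c\delta .
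\]
In the Dirichlet case we also have $\|\Pi_{\le2\delta}\phi'(0)\|^2\lesssim\tau^2\delta^{1/2}S(\delta)$ and $\|\phi'(0)\|^2\lesssim K\tau^2$.
\end{lem}

\begin{proof}
Integrate the second identity of \eqref{Eqn:Id} against $\varphi(r/c'\delta)$, with $0<c'\le\frac12$ fixed. By \eqref{Eqn:W},
\begin{equation}\label{Eqn:Cacc}
\int\varphi(r/c'\delta)(n-p)\,dr\lesssim\delta^{-2}\fm(\delta)+K\tau .
\end{equation}

Suppose first that $W$ is localized to $|\nu|\le4\delta$. For $|r|\le\delta$ we then have $|q|\lesssim\tau^2m$ and $|p|\lesssim\mu^2m$. By \eqref{Eqn:Cacc} and \eqref{Eqn:Mu},
\begin{equation}\label{Eqn:Loc}
\int_{|r|\le\delta/2}(n+\mu^2m)\,dr\lesssim\mu^2\min\big(1,\delta^{1/2}S(\delta)\big).
\end{equation}
The first identity of \eqref{Eqn:Id} now gives, with integrals over $|r|\le\delta/2$,
\[
\sup_{|r|\le\delta/2}|e|\lesssim\delta^{-1}\int|e|+\int|e'|\lesssim\tau^2\delta^{1/2}S(\delta)+K\tau\mu\lesssim\tau^2\delta^{1/2}S(\delta).
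\]
At $r=0$ this is the bound for $\Pi_{\le2\delta}\phi'(0)$. For $W=\phi$ we have $\int_0^1(|e|+|e'|)\lesssim K\tau^2$, which bounds $\phi'(0)$.

For the first statement, when $\delta>\delta_*$ we split $\Pi_\delta$ according to the sign of $\nu$. As $\nu\le1$, both parts have the form required in \eqref{Eqn:W}. There are three cases.

\begin{itemize}
\item $\delta/2\le\nu\le2\delta$. Then $p\gtrsim\mu^2m$ for $|r|\le c\delta$. So $m\lesssim\mu^{-2}e\lesssim\delta^{-1/2}S(\delta)$.

\item $\nu\le-\delta/2$. Then $-p\ge\big((1-C|r|)(1+\delta)-1\big)\tau^2m\gtrsim\mu^2m$ for $|r|\le2c\delta$. By \eqref{Eqn:Cacc} and $\delta^{-3/2}\le\tau$,
\begin{equation}\label{Eqn:Ell}
\int_{|r|\le c\delta}(n+\mu^2m)\,dr\lesssim\tau S(\delta).
\end{equation}

\item $\delta=\delta_*$. Then $\mu^2\sim K\tau$ or $\mu^2\delta^{1/2}\sim\tau$. So \eqref{Eqn:Ell} follows from \eqref{Eqn:Loc}.
\end{itemize}
In the last two cases, since $\delta\ge\mu^{-1}$, the one-dimensional Sobolev inequality and \eqref{Eqn:Ell} give $m\lesssim\mu^{-1}\tau S(\delta)=\delta^{-1/2}S(\delta)$ for $|r|\le c\delta$.
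\end{proof}

\subsection{Collars}

The next lemma is where the concavity is used.

\begin{lem}\label{Lem:Collar}
For every $\epsilon>0$ and all dyadic $\delta\in[\delta_*,1]$, $S(\delta)\lesssim_\epsilon\tau^\epsilon K$.
\end{lem}

\begin{proof}
Fix $0<\alpha<\beta<\frac12$ with $\alpha\ge\frac12-\epsilon$, and let $Z:=\max_\delta\delta^{-\alpha}\fm(\delta)$. Then $S(\delta)\le(K+Z)\delta^{\alpha-\frac12}$, so it suffices to prove $Z\lesssim K$.

Let $\Gamma_1,\Gamma_2$ be large dyadic constants, and put $\delta_1:=\Gamma_1\delta$ and $\delta_2:=\Gamma_2\delta_1$. Only constants with a subscript $\Gamma$ may depend on them. We may assume that $\delta$ is small in terms of $\Gamma_1,\Gamma_2$, since otherwise $\delta^{-\alpha}\fm(\delta)\lesssim_\Gamma1$. In particular we assume $4\delta_2^2\le\delta_1$.

Summing Lemma \ref{Lem:Trace} over the scales larger than $\delta_1$ gives
\begin{equation}\label{Eqn:NonGl}
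\int_{|r|\le\delta}\|(1-\Pi_{\le\delta_1})\phi\|^2dr\lesssim\delta\,\delta_1^{\alpha-1}(K+Z)=\Gamma_1^{\alpha-1}\delta^\alpha(K+Z).
\end{equation}

Now take $W=\Pi_{\le\delta_1}\phi$ and $|r|\le2\delta_2$. Strict concavity gives $q\sim\|dW\|^2\sim\tau^2m$. Taylor's formula gives
\[
p=\jb{R(0)W,W}+rq+O(r^2\tau^2m),\qquad|\jb{R(0)W,W}|\lesssim\tau^2\delta_1m .
\]
Hence, for some constant $C_0\ge3$,
\begin{equation}\label{Eqn:pq}
p\le(r+C_0\delta_1)\,q .
\end{equation}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Define
\[
a(r):=\chi(r/\delta_1)\,(C_0+r/\delta_1)^{-\beta}\,\varphi(r/\delta_2).
\]
Differentiating the three factors in turn, we get $a'=b_0-b_1-b_2$ with all $b_j\ge0$. They satisfy
\[
(r+C_0\delta_1)b_1=\beta a,\qquad(r+C_0\delta_1)b_2\lesssim\Gamma_2^{-\beta},
\]
and $b:=b_0+b_1+b_2$ satisfies $b\lesssim\delta_1^{-1}$ and $|b''|\lesssim\delta_1^{-3}\jb{r/\delta_1}^{-3}$.

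Put $\omega:=\frac12m''-\re\jb{f,W}$. By \eqref{Eqn:Id}, $e=2n-\omega=2p+\omega$. Therefore
\[
a'e\ge-2(b_1+b_2)p-b\,\omega .
\]
Moreover $\int(ae)'\,dr\le0$: this integral is $-a(0)n(0)$ in the Dirichlet case, and $0$ otherwise. Using \eqref{Eqn:Id} and \eqref{Eqn:pq}, and integrating $bm''$ by parts twice, we obtain
\[
(1-2\beta)\int aq\lesssim\Gamma_2^{-\beta}\tau^2\fm(2\delta_2)+\int|b''|m+\int\big(a\|W'\|+b\|W\|\big)\|f\| .
\]

We bound the three terms on the right. The first is $\lesssim\tau^2\Gamma_2^{\alpha-\beta}\delta_1^\alpha Z$. The second is $\lesssim\delta_1^{\alpha-3}Z\le\tau^2\Gamma_1^{-3}\delta_1^\alpha Z$, because $\delta^{-3}\le\tau^2$. For the third, \eqref{Eqn:W} gives $\|f\|_{L^2(|r|\le4\delta_2)}\lesssim_\Gamma K\tau$. The argument for \eqref{Eqn:Loc}, with the cutoff $\varphi(r/2\delta_2)$, gives $\int_{|r|\le2\delta_2}n\lesssim_\Gamma\tau^2\delta_1$. Since $b\lesssim\tau\delta_1^{1/2}$, the third term is $\lesssim_\Gamma K\tau^2\delta_1^{1/2}$.

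On $|r|\le\delta_1$ we have $aq\gtrsim\tau^2m$. Adding \eqref{Eqn:NonGl}, we conclude that
\[
\delta^{-\alpha}\fm(\delta)\le C\big(\Gamma_1^{\alpha-1}+\Gamma_1^{\alpha-3}+\Gamma_1^\alpha\Gamma_2^{\alpha-\beta}\big)Z+C_\Gamma K .
\]
Choose $\Gamma_1$, and then $\Gamma_2$, so large that the coefficient of $Z$ is at most $\frac12$. Taking the maximum over $\delta$ gives $Z\lesssim K$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Pair}}

Normalize $w$ and $\phi$ in $L^2$. We apply the two lemmas to $w$, in the Dirichlet case with $K=1$, and to $\phi$. Lemma \ref{Lem:Trace} gives $\|w'(0)\|\lesssim\tau$. Decompose $\phi(0)=\sum_\delta\Pi_\delta\phi(0)$, with the $\delta_*$ that belongs to $\phi$; it is at least the one that belongs to $w$. For $\delta<1$ we have $\Pi_\delta=\Pi_{\le2\delta}\Pi_\delta$. So Lemmas \ref{Lem:Trace} and \ref{Lem:Collar} give
\[
|\jb{w'(0),\Pi_\delta\phi(0)}|\lesssim\big(\tau^{2+\epsilon}\delta^{1/2}\big)^{1/2}\big(\tau^\epsilon\delta^{-1/2}K\big)^{1/2}=\tau^{1+\epsilon}K^{1/2}.
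\]
For $\delta=1$ the same bound follows from $\|w'(0)\|\lesssim\tau$. There are $O(\log\tau)$ values of $\delta$, and $\epsilon$ is arbitrary. \qed

\end{document}
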